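\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\CNL}{\mathrm{CNL}}
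\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\rb}{\overline{r}}
\newcommand{\rhob}{\overline{\rho}}
\newcommand{\ord}{\mathrm{ord}}

\title{Hida families without classical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Hida family need not contain any classical point. Let $F$ be a CM field which properly contains an imaginary quadratic field, and let $n \geq 2$. For almost all primes $p$ split in $F$ (in the sense of density), we construct infinitely many irreducible components of the ordinary eigenvarieties of $\PGL_n$ over $F$ on which no point has locally algebraic weight. These components are polydiscs of the expected dimension, and they carry residually irreducible Galois representations. They are obtained from a conjugate self-dual family by introducing a tame character of order $p$, which displaces the family in weight space by an irrational amount. The results are unconditional.
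\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a CM field with maximal totally real subfield $F^+$, and let $G = \PGL_n$ for some $n \geq 2$. Write $X$ for the symmetric space of $G(F \otimes_\bbQ \bbR)$. Each neat open compact subgroup $K \subset G(\bbA_F^\infty)$ determines a manifold
\[ Y_K = G(F) \backslash \left( X \times G(\bbA_F^\infty)/K \right). \]
Fix an odd prime $p$ which splits completely in $F$, the ring of integers $\cO$ of a finite extension of $\bbQ_p$, and a tame level $K^p$. Let $\Iw(c) \subset G(\cO_F \otimes \bbZ_p)$ be the group of elements which are upper-triangular and unipotent modulo $p^c$. Hida's ordinary homology groups are
\[ H_\ast^\ord(K^p) = \varprojlim_c H_\ast(Y_{K^p \Iw(c)}, \cO)^\ord. \]
They are finite modules over $\Lambda = \cO \llbracket T(\cO_F \otimes \bbZ_p)(p) \rrbracket$, where $T \subset G$ is the diagonal torus. This is a power series ring over $\cO$ in $2 l_0$ variables, where
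\[ l_0 = (n-1)[F^+ : \bbQ]. \]
Let $S$ be a finite set of places containing those above $p$ and those where $K^p$ is not hyperspecial. The Hecke operators outside $S$, together with the $\mathbf{U}$-operators and diamond operators at $p$, generate a finite $\Lambda$-algebra $\bbT^S(K^p)$ of endomorphisms of $H_\ast^\ord(K^p)$. A \emph{Hida family} is an irreducible component of $\Spec \bbT^S(K^p)$ of characteristic $0$. Hida conjectures that non-Eisenstein families have relative dimension $l_0$ over $\cO$ \cite{Hid98}.

A $\overline{\bbQ}_p$-point of a Hida family has a weight, which is a character of $T(\cO_F \otimes \bbZ_p)(p)$. The point is called classical if it comes from an ordinary vector in a cohomological automorphic representation, and in this case its weight is locally algebraic. For $\GL_2$ over $\bbQ$, or for a definite unitary group, families cover components of weight space, and classical points are dense in each of them. In the present setting a family is expected to have half the dimension of weight space, and even the following is unclear.

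\begin{question}\label{q_main}
Does every non-Eisenstein Hida family contain a classical point?
\end{question}

The scarcity of classical points was brought to light by Calegari--Mazur \cite{CM09} for $\GL_2$ over imaginary quadratic fields, and by Ash--Pollack--Stevens \cite{APS08} for $\GL_3$ over $\bbQ$. Loeffler \cite{Loe11} observed that the arguments then available did not establish the existence of a family with only finitely many classical points. Serban \cite{Serb} went on to prove finiteness for some explicit Bianchi families, and Rawson \cite{Raw} has computed the tangent directions of others. All of these examples rest on machine calculations with individual eigenforms. On the Galois side there are general constructions of families with few automorphic specializations (\cite[Theorem 1.5]{CM09}, \cite{Chi}). Calegari and Mazur expected their theorem to have an automorphic counterpart, but those constructions do not show that the families occur in homology.

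We answer Question \ref{q_main} in the negative, in every rank.

\begin{theorem}\label{thm_main}
Let $F$ be a CM field which contains an imaginary quadratic field, with $F^+ \neq \bbQ$, and let $n \geq 2$. Let $p$ be a prime which splits completely in $F$ and lies outside a certain set of density $0$, and let $\cO = W(\bbF_{p^2})[\zeta_p]$. Then there are infinitely many tame levels $K^p$ for which $\Spec \bbT^S(K^p)$ has an irreducible component $Z$ \textup{(}with its reduced structure\textup{)} satisfying the following conditions:
\begin{enumerate}
\item $Z \cong \Spec \cO \llbracket X_1, \dots, X_{l_0} \rrbracket$, and $Z \to \Spec \Lambda$ is a closed immersion.
\item The residual Galois representation attached to $Z$ is absolutely irreducible.
\item No $\overline{\bbQ}_p$-point of $Z$ has locally algebraic weight, and none has a Hodge--Tate Galois representation. In particular, $Z$ contains no classical point.
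\end{enumerate}
The Galois representations carried by these components have pairwise distinct sets of ramified places.
\end{theorem}

To our knowledge no such family was known before, for any $n$ or $F$. Since the Galois representations attached to regular algebraic cuspidal representations of $\GL_n(\bbA_F)$ are de Rham \cite{AHTW}, no point of $Z$ has the Hecke eigenvalues of such a representation, whatever its weight, level or slope.

The proof begins with a conjugate self-dual residual representation $\rhob$, namely a symmetric power of the $p$-torsion of an elliptic curve. We impose the Steinberg condition at auxiliary places until \emph{every} ordinary deformation of $\rhob$ is conjugate self-dual. A certain function $t$ on weight space is then identically $1$ on the deformation space. We next allow ramification at one more place of $F^+$, with inertia acting through characters $\chi$ of order $p$. This changes nothing modulo $\zeta_p - 1$, so that now
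\[ t = 1 + (\zeta_p - 1) b \]
for some element $b$ of the deformation ring. The residue class of $b$ is computed by Galois cohomology. By taking Frobenius at the new place in a non-split torus, we force this class to lie in $\bbF_{p^2} - \bbF_p$. No locally algebraic weight is compatible with such a congruence.

The main task is to show that this deformation space has points in characteristic $0$ and is a component of the Hecke algebra. For this we compare Euler characteristics modulo $\zeta_p - 1$, an idea which comes from Taylor's Ihara avoidance \cite{Tay08} in the derived form given in \cite[\S 6.3]{ACC}. Two further ingredients are needed. First, Hida's conjecture is not known, so the families which are old at the Steinberg places might have the wrong dimension. We remove them by taking homology along the Bruhat--Tits building, which lets us make the comparison at a fixed level, without patching. Second, $\ad^0 \rhob$ has many constituents, whose Selmer groups must be killed simultaneously by places that affect all of them. We achieve this by first making each Selmer group non-zero.

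Section \ref{sec_algebra} contains two lemmas in commutative algebra. In Section \ref{sec_galois} we choose the auxiliary places and analyse the deformation rings. Section \ref{sec_iwahori} introduces the building homology of a module over an Iwahori Hecke algebra. In Section \ref{sec_homology} we collect what we need about ordinary homology and its Galois representations, and in Section \ref{sec_proof} we prove Theorem \ref{thm_main}. The two hypotheses on $F$ are used only in order to quote the local-global compatibility theorems of \cite{ACC}.

\subsection{Notation}

We write $d = [F^+ : \bbQ]$, $\delta$ for the quadratic character of $F/F^+$, and $c \in G_{F^+}$ for a complex conjugation. At a finite place $v$ we write $G_v \supset I_v$ for the decomposition and inertia groups, $k(v)$ for the residue field, $q_v = \# k(v)$, and $\Frob_v$ for a geometric Frobenius element. The $p$-adic cyclotomic character and its reduction are both denoted by $\epsilon$. If $A$ is an abelian profinite group, then $A(p)$ is its maximal pro-$p$ quotient.

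From now on $\cO = W(k)[\zeta_p]$, where $k = \bbF_{p^2}$, and $\varpi = \zeta_p - 1$. Note that $\cO/\varpi^2 = k \oplus k \varpi$ is the ring of dual numbers over $k$. We write $\CNL_\cO$ for the category of complete Noetherian local $\cO$-algebras with residue field $k$.

\section{Preliminaries in commutative algebra}\label{sec_algebra}

The first lemma is due to Calegari--Geraghty \cite{CG18}. We use it in the form given in \cite[Lemma 2.9]{KT17}.

\begin{lemma}\label{lem_cg}
Let $A$ be a regular local ring with residue field $\kappa$, and let $0 \leq l \leq \dim A$. Let $D$ be a perfect complex of $A$-modules such that $H_\ast(D \otimes^{\mathbf{L}}_A \kappa)$ is non-zero and concentrated in an interval $[q, q + l]$. Then $\dim_A H_\ast(D) \geq \dim A - l$. If equality holds, then exactly one of the groups $H_i(D)$ is non-zero.
\end{lemma}

Now let $A$ be a Noetherian $\cO$-algebra and let $\fq$ be a prime containing $\varpi$. If $N$ is a finite $A$-module such that $(N/\varpi N)_\fq$ has finite length, then so does $N[\varpi]_\fq$, and we put
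\[ h_\fq(N) = \len (N/\varpi N)_\fq - \len N[\varpi]_\fq. \]

\begin{lemma}\label{lem_herbrand}
\begin{enumerate}
\item If $N_\fq$ has finite length, then $h_\fq(N) = 0$.
\item Suppose that $N$ is supported on $V(\fp)$, where $\fp$ is a prime with $\varpi \notin \fp$ and $\fq = \fp + (\varpi)$. Then $h_\fq(N) = \len N_\fp$.
\end{enumerate}
\end{lemma}
\begin{proof}
The snake lemma shows that $h_\fq$ is additive. It vanishes on $A/\fq$, which gives the first part. In the second part, $(A/\fp)_\fq$ is a discrete valuation ring with uniformizer $\varpi$. The module $N_\fq$ is a successive extension of copies of this ring and of its residue field, and the formula holds for both.
\end{proof}

\section{Galois deformation theory}\label{sec_galois}

Fix a semistable elliptic curve $E$ over $\bbQ$, of conductor $N_E$; for example, $E = X_0(11)$. Let $r : G_\bbQ \to \GL_2(\bbZ_p)$ be the representation on $H^1(E_{\overline{\bbQ}}, \bbZ_p)$, so that $\det r = \epsilon^{-1}$. We set
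\[ \rhob = \Sym^{n-1} \rb|_{G_F}, \qquad V_j = \Sym^{2j} \rb \otimes (\det \rb)^{-j} \quad (1 \leq j \leq n-1). \]
Let $S_0$ be the set of places of $F$ dividing $N_E \cdot \mathrm{disc}(F)$. We impose the following conditions on $p$:
\begin{enumerate}
\item[(P1)] $p > 2n+1$, $p \nmid N_E$, and $p$ splits completely in $F$.
\item[(P2)] $\rb(G_{F'}) = \GL_2(\bbF_p)$, where $F'$ is the Galois closure of $F/\bbQ$.
\item[(P3)] $H^2(F_v, V_j) = 0$ for all $v \in S_0$ and all $j$.
\item[(P4)] $a_p(E) \not\equiv 0, \pm 1 \bmod p$.
\end{enumerate}

\begin{lemma}\label{lem_primes}
These conditions hold for all primes which split completely in $F$, apart from a set of density $0$.
\end{lemma}
\begin{proof}
Condition (P2) holds for large $p$ by \cite{Ser72}, and (P4) holds outside a set of density $0$ by \cite{Ser81} and the Hasse bound. By local duality, (P3) says that $H^0(F_v, V_j(1)) = 0$. If $v \nmid N_E$, then the Frobenius eigenvalues on $V_j(1)$ are the reductions of fixed algebraic numbers, which have absolute value different from $1$. If $v \mid N_E$ and $p$ is large, then $\rb(I_v)$ is unipotent and non-trivial, and $V_j(1)^{I_v}$ is a line on which $G_v$ acts by $\epsilon^{j+1}$. In either case there are no invariants when $p$ is large.
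\end{proof}

We fix such a prime $p$. Then $\rhob$ is absolutely irreducible, and $\fg = \ad^0 \rhob$ decomposes as $\fg = \bigoplus_{j=1}^{n-1} V_j$. Here $V_1 = \mathfrak{sl}_2$ is embedded by the derivative of $\Sym^{n-1}$, and $V_j$ is generated by the $j^\text{th}$ power of a non-zero nilpotent element of $V_1$. (This decomposition is used for lifting problems in \cite{Pat16}.) Let $L = F(E[p])$. By (P2), we have $\Gal(L/F^+) = \GL_2(\bbF_p) \times \Gal(F/F^+)$.

\subsection{Galois cohomology}

We consider the $2(n-1)$ self-dual $\bbF_p[G_{F^+}]$-modules
\[ M_j^+ = V_j \otimes \delta^{j+1}, \qquad M_j^- = V_j \otimes \delta^j. \]
A complex conjugation has trace $(-1)^j$ on $V_j$. Its space of invariants therefore has dimension $j$ in $M_j^+$ and dimension $j+1$ in $M_j^-$. We define local conditions $\cL_v \subset H^1(F^+_v, M)$ for each of these modules $M$.

Suppose first that $v \mid p$. Then $\rhob|_{G_v}$ is upper-triangular, with diagonal characters
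\[ \overline{\psi}_{v,i} = \alpha^{n+1-2i} \epsilon^{1-i} \qquad (1 \leq i \leq n), \]
where $\alpha$ is unramified and $\alpha(\Frob_v) = a_p(E)$. Let $\fb_j \subset V_j$ be the subspace of upper-triangular matrices. Its constituents are $(\alpha^2 \epsilon)^i$ for $0 \leq i \leq j$, and those of $V_j/\fb_j$ are $(\alpha^2\epsilon)^i$ for $-j \leq i < 0$. By (P1) and (P4), none of the former is $\epsilon$ and none of the latter is trivial. It follows that $H^1(F^+_v, \fb_j)$ is a subspace of $H^1(F^+_v, V_j)$ of dimension $h^0(F^+_v, V_j) + j + 1$. It also follows that the projection to the diagonal, $H^1(F^+_v, \fb_j) \to \Hom(G_v, \bbF_p)$, is surjective. Fix $\sigma_v \in I_v$ with $\epsilon(\sigma_v) = 1 + p$. Evaluation at $\sigma_v$ gives a surjection
\[ \wt_v : H^1(F^+_v, \fb_j) \to \bbF_p. \]
When $j = 1$ we normalize it using the basis vector $\diag(1,-1) \in \mathfrak{sl}_2$. We take $\cL_v = H^1(F_v^+, \fb_j)$ for $M_j^-$, and $\cL_v = \ker \wt_v$ for $M_j^+$.

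If $v$ lies below $S_0$, we take $\cL_v = H^1(F^+_v, M)$. This has dimension $h^0(F_v^+, M)$, by (P3).

Fix a generator $g$ of $\bbF_p^\times$, and let $\gamma = \diag(1, g) \in \Gal(L/F)$. A \emph{special} place is a place $v$ of $F^+$, of degree $1$ over $\bbQ$ and prime to $p$ and $S_0$, together with a choice of $\Frob_v$ mapping to $\gamma$. Such a place splits in $F$, and $\rb|_{G_v} = 1 \oplus \epsilon^{-1}$. Thus $M_j^\pm|_{G_v} = \bigoplus_{|i| \leq j} \bbF_p(i)$, and since $q_v$ has order $p - 1$ modulo $p$ we have
\[ H^1(F_v^+, M) = H^1(F^+_v, \bbF_p) \oplus H^1(F_v^+, \bbF_p(1)). \]
Both summands are lines, and the first consists of the unramified classes. The same is true for $M(1)$. Fix bases of the lines $M/(\gamma - 1)$ and $M(1)/(\gamma - 1)$. Evaluation of cocycles at $\Frob_v$ then defines functionals $u_v$, whose kernels are the second summands. The Tate pairing takes the form
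\begin{equation}\label{eqn_pairing}
\langle x, y \rangle_v = u_v(x) s_v(y) + s_v(x) u_v(y),
\end{equation}
for unique functionals $s_v$ whose kernels are the unramified classes.

Let $Q$ be a finite set of special places. We take $\cL_v = \ker u_v$ for $v \in Q$, so that $\cL_v^\perp = \ker u_v$ as well, and we take the unramified condition at all remaining finite places. This defines a Selmer group $\Sel_Q(M) \subset H^1(F^+, M)$ and a dual Selmer group $\Sel_Q^\ast(M) \subset H^1(F^+, M(1))$. In the Greenberg--Wiles formula \cite[\S 2.3]{DDT}, the terms at the $d$ places above $p$ cancel those at the $d$ infinite places, and all other terms vanish. Hence
\begin{equation}\label{eqn_balanced}
\dim \Sel_Q(M) = \dim \Sel^\ast_Q(M).
\end{equation}
We denote this number by $h_Q(M)$.

\subsection{Auxiliary places}

\begin{lemma}\label{lem_cheb}
Let $N_1, \dots, N_m$ be distinct modules from among the $M_j^\pm$ and $M_j^\pm(1)$, and let $\beta \in \Gal(L/F)$. For each $i$, let $H_i \subset H^1(F^+, N_i)$ be a finite subspace and let $\lambda_i : H_i \to N_i/(\beta - 1)$ be a linear map. Then there are infinitely many places $v$ of $F^+$, of degree $1$ over $\bbQ$, at which all the $H_i$ are unramified and for which some choice of $\Frob_v$ maps to $\beta$ and satisfies $x(\Frob_v) \equiv \lambda_i(x)$ for all $i$ and all $x \in H_i$.
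\end{lemma}
\begin{proof}
The modules $N_i$ are absolutely irreducible and pairwise non-isomorphic. We have $H^1(\SL_2(\bbF_p), \Sym^{2j}) = 0$ because $2j < p - 3$, and so $H^1(L/F^+, N_i) = 0$. These two facts imply that restriction of cocycles gives a surjection $G_L \to \bigoplus_i \Hom(H_i, N_i)$. Any lift of $\beta$ to $G_F$ can therefore be multiplied by an element of $G_L$ so as to give the required values. Now apply the Chebotarev density theorem.
\end{proof}

The next proposition uses Ramakrishna's method \cite{Ram02}. The difficulty is that a place which shrinks one Selmer group may enlarge another that was already zero. To get round it we use pairs of places, as in \cite{KLR05}.

\begin{proposition}\label{prop_kill}
There is a non-empty finite set $Q$ of special places such that $h_Q(M_j^\pm) = 0$ for all $j$ and both signs.
\end{proposition}
\begin{proof}
Let $Q$ be any finite set of special places, and let $v \notin Q$ be special. We have the following rules.
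\begin{enumerate}
\item[(a)] If $u_v(\Sel_Q(M)) = 0$, then $\Sel_Q(M) \subset \Sel_{Q \cup \{v\}}(M)$.
\item[(b)] If $u_v(\Sel_Q(M)) \neq 0$ and $u_v(\Sel^\ast_Q(M)) = 0$, then $h_{Q \cup \{v\}}(M) = h_Q(M)$.
\item[(c)] If $u_v(\Sel_Q(M)) \neq 0$ and $u_v(\Sel^\ast_Q(M)) \neq 0$, then $h_{Q \cup \{v\}}(M) = h_Q(M) - 1$.
\end{enumerate}
The first is clear. For the others, take $x \in \Sel_Q(M)$ with $u_v(x) \neq 0$. If $y \in \Sel^\ast_{Q \cup \{v\}}(M)$, then global reciprocity and (\ref{eqn_pairing}) give $u_v(x) s_v(y) = 0$, so $y$ is unramified at $v$. Hence $\Sel^\ast_{Q \cup \{v\}}(M)$ is the kernel of $u_v$ on $\Sel_Q^\ast(M)$, which proves (b) and (c).

We claim that $Q$ can be chosen with $h_Q(M) \geq 1$ for every $M$. Suppose that $h_Q(M) = 0$ for some $M$. For each special $v \notin Q$, the Greenberg--Wiles formula gives a unique class $x_v \in H^1(F^+, M)$ which satisfies the local conditions away from $v$ and has $s_v(x_v) = 1$. There is a similar class $y_v \in H^1(F^+, M(1))$. Put $a_v = u_v(x_v)$. The classes $x_v$ are linearly independent, as are the $y_v$. By Lemma \ref{lem_cheb}, we can choose distinct special places $v_0, \dots, v_p$ in turn, so that each $u_{v_j}$ kills $\Sel_Q(M')$ for all $M' \neq M$, and so that
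\[ u_{v_j}(x_{v_i}) = a_{v_i}, \qquad u_{v_j}(y_{v_i}) = -a_{v_i} \qquad (i < j). \]
Reciprocity for the pair $x_{v_j}, y_{v_i}$ then gives $u_{v_i}(x_{v_j}) = a_{v_i}$. There exist $i < j$ with $a_{v_i} = a_{v_j}$. The non-zero class $x_{v_i} - x_{v_j}$ is killed by both $u_{v_i}$ and $u_{v_j}$. Adding these two places to $Q$ therefore makes $h_Q(M)$ positive, and by (a) it decreases no other $h_Q(M')$. The claim follows by repetition.

Once every $h_Q(M)$ is positive, Lemma \ref{lem_cheb} allows us to choose between (b) and (c) independently for each $M$. We add places which satisfy (b) for those $M$ with $h_Q(M) = 1$ and (c) for the others, until $h_Q(M) = 1$ for all $M$. We finish by adding a place which satisfies (c) for all $M$.
\end{proof}

We fix such a set $Q$ for the rest of the paper. We also fix a place $v_0 \mid p$ of $F^+$, and an element $\beta \in \SL_2(\bbF_p) \subset \Gal(L/F)$ of order $p + 1$. The eigenvalues of $\beta$ lie in $k - \bbF_p$.

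\begin{proposition}\label{prop_w}
There are infinitely many places $w_0$ of $F^+$, of degree $1$ over $\bbQ$ and prime to $p$, $S_0$ and $Q$, such that $\Frob_{w_0}$ maps to $\beta$ and there is a class $x \in H^1(F^+, M_1^-)$ with the following properties:
\begin{enumerate}
\item $x$ satisfies the local conditions defining $\Sel_Q(M_1^-)$ away from $w_0$.
\item $x$ is ramified at $w_0$ and at every place of $Q$.
\item $\wt_{v_0}(x) \neq 0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M = M_1^-$. For $v \in Q \cup \{ v_0 \}$, define a hyperplane $\cL'_v \subset \cL_v$ by taking $\cL'_v = 0$ if $v \in Q$ and $\cL'_{v_0} = \ker \wt_{v_0}$. If we replace the single condition $\cL_v$ by $\cL'_v$, then the Selmer group remains zero, so the dual Selmer group is spanned by one non-zero class $y_v$. This class fails the condition $\cL_{v'}^\perp$ exactly when $v' = v$, so the $y_v$ are linearly independent.

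The space $M(1)/(\beta - 1)$ is a line. By Lemma \ref{lem_cheb}, there are infinitely many $w_0$ with Frobenius $\beta$ at which every $y_v$ is unramified and non-zero. We have $q_{w_0} \equiv 1 \bmod p$, and $H^1(F^+_{w_0}, M)$ is a plane in which the unramified classes form a line. Dropping the condition at $w_0$ therefore produces a non-zero class $x$, which is ramified at $w_0$ because $\Sel_Q(M) = 0$. Reciprocity gives $\langle x, y_v \rangle_v = - \langle x, y_v \rangle_{w_0} \neq 0$. Hence $x$ does not lie in $\cL'_v$ for any $v \in Q \cup \{ v_0 \}$.
\end{proof}

\subsection{Deformation rings}

Fix $w_0$ and $x$ as in Proposition \ref{prop_w}. Let $S_p$, $Q_F$ and $W$ be the sets of places of $F$ above $p$, $Q$ and $w_0$ respectively, and put $S = S_0 \cup S_p \cup Q_F \cup W$. Let $R \in \CNL_\cO$ be the ring which represents the deformations $\rho$ of $\rhob \otimes k$ satisfying the following conditions:
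\begin{enumerate}
\item[(D1)] $\rho$ is unramified outside $S$, and $\det \rho = \epsilon^{n(1-n)/2}$.
\item[(D2)] For $v \in S_p$, $\rho|_{G_v}$ is conjugate to an upper-triangular representation whose diagonal characters $\psi_{v,i}$ lift the $\overline{\psi}_{v,i}$.
\item[(D3)] For $v \in Q_F$ and $\sigma \in G_v$, the characteristic polynomial of $\rho(\sigma)$ is $\prod_{i=1}^n (X - \epsilon^{1-i}(\sigma))$.
\end{enumerate}
The filtration in (D2) is unique, because the $\overline{\psi}_{v,i}$ are distinct.

\begin{lemma}\label{lem_twist}
Let $A \in \CNL_\cO$ be a domain, and let $\rho$ be a lifting of $\rhob$ to $A$ which satisfies \textup{(D1)}. Let $v \in Q_F$. Suppose that, over an algebraic closure of the fraction field of $A$, the semisimplification of $\rho|_{G_v}$ is an unramified twist of $\bigoplus_{i=1}^n \epsilon^{1-i}$. Then \textup{(D3)} holds at $v$.
\end{lemma}
\begin{proof}
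Let $\eta$ be the value of the twisting character at $\Frob_v$. The trace of $\rho(\Frob_v)$ is $\eta(1 + q_v + \dots + q_v^{n-1})$, and the second factor is a unit. Hence $\eta$ lies in $A$ and has residue $1$. By (D1) we have $\eta^n = 1$, and so $\eta = 1$.
\end{proof}

If $w \in W$, then $q_w \equiv 1 \bmod p$ and $\rhob(\Frob_w)$ has $n$ distinct eigenvalues in $k$. We fix an ordering of them. As is usual at Taylor--Wiles places, every lifting of $\rhob|_{G_w}$ then decomposes as a sum of characters $\psi_{w,1} \oplus \dots \oplus \psi_{w,n}$. A \emph{type} is a tuple $\chi = (\chi_{w,i})$ of characters $k(w)^\times \to \mu_p(\cO)$, for $w \in W$ and $1 \leq i \leq n$, such that $\prod_i \chi_{w,i} = 1$ for each $w$. We regard $\chi_{w,i}$ as a character of $I_w$ by class field theory, and write $R_\chi$ for the quotient of $R$ over which $\psi_{w,i}|_{I_w} = \chi_{w,i}$ for all $w$ and $i$. Thus $R_\chi/(\varpi) = R_1/(\varpi)$.

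Fix a place $v$ of $F$ above $v_0$. We define
\begin{equation}\label{eqn_t}
t = (1+p)^{n-1} \, \psi_{v,1}(\sigma_v) \, \psi_{v^c, n}(\sigma_{v^c}) \in R^\times.
\end{equation}

\begin{proposition}\label{prop_tangent}
For every type $\chi$, the $\cO$-algebra $R_\chi$ is a quotient of $\cO \llbracket X_1, \dots, X_{l_0} \rrbracket$, and it is topologically generated by the elements $\psi_{v',i}(\sigma_{v'})$ with $v' \in S_p$. Moreover, $t = 1$ in $R_1$.
\end{proposition}
\begin{proof}
We calculate the tangent space of $R_1/(\varpi)$, using the decomposition
\[ H^1(F, \fg) = \bigoplus_j H^1(F^+, M_j^+) \oplus H^1(F^+, M_j^-). \]
To first order, (D2) says that the class comes locally from $\bigoplus_j \fb_j$. Condition (D3) says that the diagonal part of the cocycle vanishes, which is the condition $\ker u_v$ on each $V_j$. The tangent space is therefore
\[ \bigoplus_j \left( \Sel'_Q(M_j^+) \oplus \Sel_Q(M_j^-) \right) \otimes_{\bbF_p} k, \]
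where $\Sel'_Q$ is defined like $\Sel_Q$, but without the requirement that the maps $\wt$ vanish. By Proposition \ref{prop_kill}, $\Sel_Q(M_j^-) = 0$ and the maps $\wt$ embed $\Sel'_Q(M_j^+)$ in $\bbF_p^d$. This proves the first sentence.

Let $\iota$ be the involution of $\GL_n$ which sends a matrix to the inverse of its adjoint, for the $\SL_2$-invariant form on $\Sym^{n-1}$. Put $J = \Sym^{n-1} r(c)$ and
\[ \rho^\dagger(\sigma) = \epsilon(\sigma)^{1-n} \, \iota\!\left( J \rho(c \sigma c) J^{-1} \right). \]
Then $\rhob^\dagger = \rhob$ and $\rho^{\dagger\dagger} = \rho$. The operation $\dagger$ preserves (D1)--(D3), so it induces involutions of $R$ and $R_1$. The derivative of $\iota$ acts on $V_j$ by $(-1)^{j+1}$, and so $\dagger$ acts on $H^1(F^+, M_j^\pm)$ by $\pm 1$. In particular, it acts trivially on the tangent space of $R_1/(\varpi)$. Since $p$ is odd, it acts trivially on $R_1$. It remains to observe that
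\begin{equation}\label{eqn_t_dagger}
t = \psi_{v,1}(\sigma_v)/\psi^\dagger_{v,1}(\sigma_v),
\end{equation}
where $\psi_{v,1}^\dagger$ is the first diagonal character of $\rho^\dagger|_{G_v}$.
\end{proof}

\begin{proposition}\label{prop_irrational}
There is a type $\chi \neq 1$ with the following properties:
\begin{enumerate}
\item There is an $\cO$-algebra map $R_\chi \to \cO/\varpi^2$, corresponding to a lifting $\rho$, such that for each $v' \in Q_F$ some element of $\rho(I_{v'})$ has the form $1 + \varpi N$ with $N \in M_n(k)$ regular nilpotent.
\item No local $\cO$-algebra map $R_\chi \to \overline{\bbZ}_p$ sends $t$ into $\mu_{p^\infty} \cdot (1 + p\bbZ_p)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\theta \in k^\times$ with $\theta^p = -\theta$. View the restriction of $x$ to $G_F$ as a cocycle with values in $V_1 \subset \fg$, and put
\[ \rho = (1 + \varpi \theta x) \rhob : G_F \to \GL_n(\cO/\varpi^2). \]
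This lifting satisfies (D1)--(D3), by Proposition \ref{prop_w}(1).

Let $w \in W$ and $\tau \in I_w$. Since $q_w \equiv 1 \bmod p$, the element $x(\tau) \in \mathfrak{sl}_2(\bbF_p)$ commutes with $\rb(\Frob_w)$, which generates a non-split torus. Its eigenvalues $\pm a$ therefore satisfy $a^p = -a$, so that $\theta a \in \bbF_p$. It follows that each $\psi_{w,i}(\tau)$ lies in $1 + \varpi \bbF_p$. Reduction modulo $\varpi^2$ identifies $\mu_p(\cO)$ with this group. Hence $\rho$ is a point of $R_\chi$ for a unique type $\chi$, which is non-trivial because $x$ is ramified at $w_0$.

If $v' \in Q_F$, then $x(I_{v'})$ is non-zero and lies in the line $\bbF_p(1) \subset V_1$. The non-zero elements of this line are regular nilpotent in $\fg$. This proves (1).

By Proposition \ref{prop_tangent}, we can write $t = 1 + \varpi b$ in $R_\chi$. We compute the residue $\overline{b} \in k$ of $b$ by evaluating at $\rho$. Since $x \in H^1(F^+, M_1^-)$, the lifting $\rho^\dagger$ is equivalent to $(1 - \varpi \theta x)\rhob$. The image of $\diag(1,-1)$ in $\fg$ has first entry $n - 1$, so (\ref{eqn_t_dagger}) gives
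\[ \overline{b} = 2(n-1) \wt_{v_0}(x) \, \theta \notin \bbF_p. \]
Suppose that $t$ maps to $\zeta u \in \overline{\bbZ}_p$, with $\zeta \in \mu_{p^\infty}$ and $u \in 1 + p\bbZ_p$. As $b$ is a unit and $u \equiv 1 \bmod \varpi^2$, the element $\zeta - 1$ has the same valuation as $\varpi$. Thus $\zeta = \zeta_p^m$ for some integer $m$, and $\zeta u \equiv 1 + m \varpi \bmod \varpi^2$. This gives $\overline{b} = m \in \bbF_p$, a contradiction.
\end{proof}

\section{Iwahori Hecke algebras and the building}\label{sec_iwahori}

Let $G_Q = \prod_{v \in Q_F} G(F_v)$, let $I \subset G_Q$ be the standard Iwahori subgroup, and let $\cH = \cO[I \backslash G_Q / I]$, with centre $\fz$. For $v \in Q_F$ and $\sigma$ in the Weil group of $F_v$, there is a polynomial $P_{v, \sigma}(X) \in \fz[X]$ which interpolates the characteristic polynomial of $\sigma$ under the arithmetically normalized local Langlands correspondence \cite[\S 2.2]{ACC}. The coefficients of these polynomials generate $\fz$, and $P_{v,\sigma} = (X-1)^n$ if $\sigma \in I_v$. On an unramified character of $G_Q$, they give an unramified twist of $\bigoplus_{i=1}^n \epsilon^{1-i}$.

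The building of $G_Q$ is a contractible polysimplicial complex of dimension $m = (n-1) \# Q_F$. Let $G^0_Q \subset G_Q$ be the finite index subgroup of elements whose determinants all have valuation divisible by $n$. It acts on the building with the closed chamber fixed by $I$ as a strict fundamental domain. The stabilizer of a face $f$ of this chamber is a parahoric subgroup $P_f \supset I$, which fixes $f$ pointwise.

Each $q_v$ has order $p - 1 > n$ modulo $p$, so $P_f$ has pro-order prime to $p$ and defines an idempotent $e_f \in \cH$. For the same reason, the functor of $I$-invariants is exact. We induce the cellular chain complex of the building from $G^0_Q$ to $G_Q$ and take $I$-invariants. The result is a projective resolution
\[ 0 \to \cH \to \bigoplus_{\dim f = m-1} \cH e_f \to \dots \to \bigoplus_{\dim f = 0} \cH e_f \to \cO[G_Q/G_Q^0] \to 0 \]
(compare \cite[Ch.\ X]{BW00}). For a right $\cH$-module $M$, we define
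\[ B_j(M) = \Tor_j^\cH(M, \cO[G_Q/G_Q^0]). \]

\begin{lemma}\label{lem_building}
Let $A$ be a commutative Noetherian $\fz$-algebra, and let $M$ be a right $A \otimes_\fz \cH$-module which is finite over $A$. Let $\fr$ be a prime of $A$.
\begin{enumerate}
\item The $A$-modules $B_j(M)$ are finite, and they vanish unless $0 \leq j \leq m$.
\item If $B_j(M)_\fr \neq 0$, then $\fz \to A/\fr$ is the character by which $\fz$ acts on some character of $G_Q/G_Q^0$, with values in an algebraically closed field containing $A/\fr$.
\item If $M_\fr e_f = 0$ for every proper face $f$, then $B_m(M)_\fr = M_\fr$, and $B_j(M)_\fr = 0$ for $j \neq m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The groups $B_j(M)$ are computed by a complex with terms $\bigoplus_{\dim f = j} M e_f$. This gives the first and third parts. The actions of $\fz$ on the Tor groups through their two arguments agree. Hence $B_j(M)$ is killed by the kernel of $\fz \to \cO[G_Q/G^0_Q]$. The target of this map is a finite commutative $\cO$-algebra, and the second part follows.
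\end{proof}

\section{Ordinary completed homology}\label{sec_homology}

\subsection{Set-up}

\begin{lemma}\label{lem_Pi}
There is a cuspidal automorphic representation $\Pi$ of $G(\bbA_F)$, cohomological for the trivial coefficient system, with the following properties. It is unramified outside $S_0 \cup Q_F$, and it is an unramified twist of the Steinberg representation at each place of $Q_F$. For a suitable isomorphism $\overline{\bbQ}_p \cong \mathbb{C}$, it is ordinary and has residual representation $\rhob$.
\end{lemma}
\begin{proof}
The curve $E$ is modular over $F^+$, by Dieulefait's base change theorem \cite{Die15}, and $\rb(G_{F^+}) = \GL_2(\bbF_p)$ with $p \geq 7$. Under these conditions $\rb|_{G_{F^+}}$ has a modular lift of parallel weight $2$ and determinant $\epsilon^{-1}$ with any prescribed inertial types and monodromy operators that are realized by local lifts, and it can be taken to be ordinary if the local lifts at $p$ are (\cite{Gee11}, \cite[Th\'eor\`eme 3.2.2]{BD14}). At $v \in Q$ we prescribe the Steinberg type. It is realized by a non-split extension of $\epsilon^{-1}$ by $1$ whose class is divisible by $p$. At all other places we prescribe the type of $r$.

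The resulting Hilbert modular form is not of CM type, because $Q \neq \emptyset$. Its symmetric power $\Sym^{n-1}$ is therefore cuspidal automorphic \cite{NT}. We take $\Pi$ to be the base change of this representation to $F$ \cite{AC89}, which is cuspidal because it has a Steinberg component.
\end{proof}

Let $\Delta$ be the maximal quotient of $\prod_{w \in W} T(k(w))$ of exponent $p$. A character of $\Delta$ is the same thing as a type. We define the tame level $K^p = \prod_v K_v$ as follows:
\begin{itemize}
\item If $v \notin S$, then $K_v = G(\cO_{F_v})$.
\item If $v \in S_0$, then $K_v$ is a principal congruence subgroup, deep enough that $K^p$ is neat and $\Pi_v^{K_v} \neq 0$.
\item If $v \in Q_F$, then $K_v$ is the Iwahori subgroup $\Iw_v$.
\item The group $\prod_{w \in W} K_w$ is the kernel of $\prod_{w \in W} \Iw_w \to \Delta$.
\end{itemize}
We write $K_0^p$ for the level obtained by replacing $K_w$ with $\Iw_w$ for each $w \in W$.

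We use the derived form of Hida theory due to Khare--Thorne \cite[Proposition 6.6 and \S 6.6]{KT17}; their construction applies without change to the manifolds $Y_K$. It gives a perfect complex $C$ of $\Lambda[\Delta]$-modules with
\begin{equation}\label{eqn_control}
H_\ast(C) = H_\ast^\ord(K^p), \qquad H_\ast(C \otimes^{\mathbf{L}}_{\Lambda[\Delta]} \cO) = H_\ast(Y_{K_0^p \Iw(1)}, \cO)^\ord,
\end{equation}
where $\Lambda[\Delta] \to \cO$ is the augmentation. The generators of $\bbT^S(K^p)$, the $\mathbf{U}$-operators at $W$ and the algebra $\cH$ all act on $C$ in the derived category $\mathbf{D}(\Lambda[\Delta])$, compatibly with (\ref{eqn_control}). Our convention is that operators act on homology on the right, by the transpose of their action on cohomology.

Let $\bbT \subset \End_{\mathbf{D}(\Lambda[\Delta])}(C)$ be the $\Lambda[\Delta]$-algebra generated by the first two sets of operators and by $\fz$. It is a finite commutative $\Lambda$-algebra which commutes with $\cH$. Let $\bbT^S \subset \bbT$ be the $\Lambda$-subalgebra generated by the first set alone. The surjection $\bbT^S \to \bbT^S(K^p)$ has nilpotent kernel \cite[Lemma 2.5]{KT17}, so we identify the spectra of these rings.

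\subsection{Galois representations}

Let $\fm^S \subset \bbT^S$ be the maximal ideal attached to the ordinary vector in $\Pi$.

\begin{proposition}\label{prop_lgc}
Let $\fm$ be a maximal ideal of $\bbT$ above $\fm^S$, and let $A$ be the reduced quotient of $\bbT_\fm$. Then $A \in \CNL_\cO$, and there is a lifting $\rho_\fm : G_F \to \GL_n(A)$ of $\rhob$ with the following properties:
\begin{enumerate}
\item It satisfies \textup{(D1)}, and for $v \notin S$ the characteristic polynomial of $\rho_\fm(\Frob_v)$ is the usual Hecke polynomial.
\item It satisfies \textup{(D2)}. Under class field theory, the restriction of $\psi_{v,i} \epsilon^{i-1}$ to $I_v$ is given by the diamond operators in the $i^\text{th}$ diagonal entry.
\item For $v \in Q_F$ and $\sigma$ in the Weil group, the characteristic polynomial of $\rho_\fm(\sigma)$ is $P_{v,\sigma}$.
\item For $w \in W$, the representation $\rho_\fm|_{G_w}$ is the sum of the $n$ characters defined by the $\mathbf{U}$-operators and the diamond operators at $w$. The $i^\text{th}$ of these is given on $I_w$ by the diamond operators in the $i^\text{th}$ diagonal entry.
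\item The $\cO$-algebra $A$ is topologically generated by the traces of $\rho_\fm$. In particular, $\bbT^S \to A$ is surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
We first recall what is known for $\GL_n$ at finite level. Modulo ideals whose exponent of nilpotence is bounded independently of the level, the representations constructed by Scholze \cite{Sch15} satisfy the following.
\begin{itemize}
\item Consider a set of places prime to $p$ and stable under $c$, whose residue characteristics split in an imaginary quadratic subfield $F_0 \subset F$, and at which the level lies between the Iwahori subgroup and its pro-unipotent radical. At these places, elements of the Weil group have the characteristic polynomials predicted by the local Hecke operators \cite[Theorem 3.1.1]{ACC}.
\item Suppose that $F^+ \neq \bbQ$ and that $\rhob$ is decomposed generic. On the ordinary part, and for $v \mid p$, the Hecke operators at $v$ define characters $\psi_{v,i}$ as in (2). Each $\sigma \in G_v$ has characteristic polynomial $\prod_i (X - \psi_{v,i}(\sigma))$, and
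\begin{equation}\label{eqn_det_ord}
(\rho(g_1) - \psi_{v,1}(g_1)) \cdots (\rho(g_n) - \psi_{v,n}(g_n)) = 0
\end{equation}
for all $g_1, \dots, g_n \in G_v$ \cite[Theorem 5.5.1]{ACC}.
\end{itemize}
These theorems require that $\rhob$ be absolutely irreducible, that $p$ split in $F_0$, and that $S = S^c$. They also require, for each place outside $S$, that its residue characteristic either split in $F_0$, or be unramified in $F$ and lie below no place of $S$. All of this holds here, because the places of $Q_F \cup W$ are unramified of degree $1$ over $\bbQ$. To check that $\rhob$ is decomposed generic, use (P2) to find a prime $l$, split completely in $F$, such that an eigenvalue of $\rb(\Frob_l)$ generates $k^\times$. No ratio of two different eigenvalues of $\Sym^{n-1} \rb(\Frob_l)$ then lies in $\bbF_p$, and these $n$ eigenvalues are distinct.

Next we pass to $G$. The group $K^p \Iw(c)$ is the image of a neat subgroup $\widetilde{K} \subset \GL_n(\bbA_F^\infty)$ of the same shape, which contains the scalar matrices $\det g$ for all $g \in \widetilde{K}$. Let $\Gamma$ be the fundamental group of a component of $Y_{K^p\Iw(c)}$, and let $\Gamma^1$ be the intersection of $\SL_n(F)$ with the corresponding conjugate of $\widetilde{K}$. Then $\Gamma^1$ embeds in $\Gamma$. Its image contains all commutators, and it contains all $n^\text{th}$ powers, since these lift to $g^n/\det g$. Its index is therefore finite and prime to $p$. It follows that the pullback from $H^\ast(Y_{K^p\Iw(c)}, \cO/\varpi^c)$ to the cohomology of the $\GL_n$-manifold is injective, so the results above hold for $G$. We pass to the limit over $c$ using Carayol's lemma and the uniform bound on nilpotence, as in \cite[\S 6.6]{ACC}. This gives (1), (3) and (4).

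For (2), choose an element of $G_v$ at which the $\overline{\psi}_{v,i}$ take distinct values. Let $e_1, \dots, e_n \in A[G_v]$ be the Lagrange polynomials in this element which satisfy $\psi_{v,i}(e_j) = \delta_{ij}$. They act as orthogonal idempotents of rank $1$. The identity (\ref{eqn_det_ord}) extends by multilinearity to $A[G_v]$. Given $j \geq i$ and $\sigma \in G_v$, take $g_a = e_j$ for $a < i$, $g_i = \sigma$, and $g_a = e_i$ for $a > i$. We obtain $e_j(\rho_\fm(\sigma) - \psi_{v,i}(\sigma))e_i = 0$, which is the required triangularity.

Finally, $\rho_\fm$ can be defined over the closed subalgebra $A' \subset A$ generated by its traces, which has residue field $k$. The characters in (2) and (4) take values in $A'$, by Hensel's lemma, because at each place they are residually distinct and $k$-valued. Together with (1) and (3), this shows that $A'$ contains all the generators of $A$.
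\end{proof}

For $w \in W$, the representation $\Pi_w$ is an irreducible unramified principal series, so every ordering of its Satake parameters occurs in its Iwahori invariants. We choose the ordering which matches the one fixed in \S \ref{sec_galois}. With this choice and the ordinary vector at $p$, the representation $\Pi$ determines a prime $\fx \subset \bbT$ of residue characteristic $0$, which lies above the augmentation ideal of $\Lambda[\Delta]$. From now on $\fm$ denotes the maximal ideal containing $\fx$. For this ideal, the $i^\text{th}$ character in Proposition \ref{prop_lgc}(4) is $\psi_{w,i}$.

\section{Families without classical points}\label{sec_proof}

Let $\chi$ be a type. We write $Z_\chi \subset \Spec \bbT_\fm$ for the reduced closed subscheme on which $\rho_\fm$ satisfies (D3) and $\Delta$ acts through $\chi$. By Propositions \ref{prop_tangent} and \ref{prop_lgc}, there are surjections
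\begin{equation}\label{eqn_surjections}
\cO \llbracket X_1, \dots, X_{l_0} \rrbracket \twoheadrightarrow R_\chi \twoheadrightarrow \cO(Z_\chi).
\end{equation}
The set $Z_\chi \cap V(\varpi)$ does not depend on $\chi$. We put
\[ C_\chi = C_\fm \otimes^{\mathbf{L}}_{\cO[\Delta], \chi} \cO, \qquad \overline{C} = C_\fm \otimes^{\mathbf{L}}_{\cO[\Delta]} k. \]
These are perfect complexes of $\Lambda$-modules with commuting actions of $\bbT_\fm$ and $\cH$, and $C_\chi \otimes_\cO^{\mathbf{L}} k = \overline{C}$ for every $\chi$. Combining Lemma \ref{lem_building}(2), Proposition \ref{prop_lgc}(3) and Lemma \ref{lem_twist}, we obtain the following fact:
\begin{quote}
$(\ast)$ If $M$ is a $\bbT_\fm \otimes_\fz \cH$-module which is finite over $\bbT_\fm$, and $\Delta$ acts on $M$ through $\chi$, then each $B_j(M)$ is supported on $Z_\chi$.
\end{quote}

We first treat the trivial type. We apply Lemma \ref{lem_cg} after localization at a point of characteristic $0$, as is done in \cite[\S 6.7]{KT17} and in Newton's appendix to \cite{Han17}. This avoids the need for any vanishing theorem for torsion.

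\begin{proposition}\label{prop_trivial_type}
The maps \textup{(\ref{eqn_surjections})} are isomorphisms when $\chi = 1$. If $\fp$ is the generic point of $Z_1$, then $B_j(H_i(C_1))_\fp$ is non-zero for exactly one pair $(i, j)$.
\end{proposition}
\begin{proof}
Let $\widehat{\Lambda}$ be the completed local ring of $\Lambda$ at the augmentation ideal. It is regular of dimension $2 l_0$. Let $D$ be the direct summand of $C_1 \otimes_\Lambda \widehat{\Lambda}$ belonging to the local factor of $\bbT \otimes_\Lambda \widehat{\Lambda}$ at $\fx$. Then $H_i(D)$ is the completion of $H_i(C_1)_\fx$. By (\ref{eqn_control}), the fibre of $D$ at the closed point has homology
\[ H_\ast(Y_{K_0^p \Iw(1)}, \cO[1/p])^\ord_\fx. \]
By Franke's theorem \cite{Fra98} and strong multiplicity one for isobaric representations \cite{JS81}, only $\Pi$ contributes to this space. The space is therefore non-zero, and it is concentrated in an interval of the form $[q_0, q_0 + l_0]$ \cite[Ch.\ III, Theorem 5.1]{BW00}. It is killed by $e_f$ for every proper face $f$, because an unramified twist of the Steinberg representation has no non-zero vector fixed by a parahoric subgroup larger than the Iwahori. Nakayama's lemma shows that the summand $D e_f$ is zero, so that $H_i(C_1)_\fx e_f = 0$ for all $i$.

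Lemma \ref{lem_building}(3) and $(\ast)$ now imply that $H_\ast(C_1)_\fx$ is supported on $Z_1$. We have $\dim Z_1 \leq l_0 + 1$ by (\ref{eqn_surjections}), and $\dim \bbT/\fx = 1$. Hence $\dim H_\ast(D) \leq l_0$. By Lemma \ref{lem_cg}, equality holds, and $H_i(C_1)_\fx \neq 0$ for a single value $i = i_0$. The support of this module thus contains a prime $\fp \in Z_1$ with $\fp \subset \fx$ and $\dim \bbT/\fp = l_0 + 1$. This forces the maps (\ref{eqn_surjections}) to be isomorphisms, with $Z_1 = V(\fp)$. By Lemma \ref{lem_building}(3), the unique pair in the statement is $(i_0, m)$.
\end{proof}

\begin{theorem}\label{thm_all_types}
The maps \textup{(\ref{eqn_surjections})} are isomorphisms for every type $\chi$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop_trivial_type}, the ideal $\fq = \fp + (\varpi)$ of $\bbT_\fm$ is prime, we have $\dim \bbT_\fm/\fq = l_0$, and $Z_\chi \cap V(\varpi) = V(\fq)$. In view of $(\ast)$, we may define
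\[ e(\chi) = \sum_{i,j} (-1)^{i+j} h_\fq\big( B_j(H_i(C_\chi)) \big). \]
We claim that this integer does not depend on $\chi$. If $M$ is as in $(\ast)$ and is killed by $\varpi$, put $e(M) = \sum_j (-1)^j \len B_j(M)_\fq$. This is finite, and it is additive in short exact sequences. For a general $M$ as in $(\ast)$, tensor the two-term complex $M \xrightarrow{\varpi} M$ with the resolution of \S \ref{sec_iwahori} and localize at $\fq$. The two spectral sequences of this double complex compute the same Euler characteristic, so
\[ \sum_j (-1)^j h_\fq(B_j(M)) = e(M/\varpi M) - e(M[\varpi]). \]
We apply this with $M = H_i(C_\chi)$, and use the exact sequences
\[ 0 \to H_i(C_\chi)/\varpi H_i(C_\chi) \to H_i(\overline{C}) \to H_{i-1}(C_\chi)[\varpi] \to 0. \]
The result is that $e(\chi) = \sum_i (-1)^i e(H_i(\overline{C}))$, which proves the claim.

Proposition \ref{prop_trivial_type} and Lemma \ref{lem_herbrand}(2) show that $e(1) \neq 0$. Hence $e(\chi) \neq 0$. By Lemma \ref{lem_herbrand}(1), one of the modules $B_j(H_i(C_\chi))_\fq$ has infinite length. Its support contains a prime strictly smaller than $\fq$, and this prime lies in $Z_\chi$ by $(\ast)$. Therefore $\dim Z_\chi \geq l_0 + 1$, and the maps (\ref{eqn_surjections}) are isomorphisms.
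\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_primes}, we may suppose that $p$ satisfies (P1)--(P4). Let $\chi$ be the type given by Proposition \ref{prop_irrational}. Let $\fr$ be the generic point of $Z_\chi$, and put $\fs = \fr \cap \bbT^S$. By Theorem \ref{thm_all_types} and Proposition \ref{prop_lgc}(5), we have
\[ \bbT^S/\fs = \bbT/\fr = R_\chi \cong \cO \llbracket X_1, \dots, X_{l_0} \rrbracket. \]
We take $Z = \Spec \bbT^S/\fs$. The map $\Lambda \to R_\chi$ is surjective, by Propositions \ref{prop_tangent} and \ref{prop_lgc}(2). Thus $Z$ satisfies conditions (1) and (2) of the theorem.

Suppose that a $\overline{\bbQ}_p$-point of $Z$ has locally algebraic weight, or that its Galois representation is Hodge--Tate. In either case, each of its characters $\psi_{v,i}$ with $v \in S_p$ agrees on an open subgroup of $I_v$ with an integer power of $\epsilon$. The value of $t$ at this point has residue $1$, so (\ref{eqn_t}) shows that it lies in $\mu_{p^\infty} \cdot (1+p)^\bbZ$. This contradicts Proposition \ref{prop_irrational}(2). Hence $Z$ satisfies condition (3).

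We must still show that $Z$ is a whole irreducible component. Let $\fs' \subset \fs$ be a minimal prime of $\bbT^S$, and put $A = \bbT^S/\fs'$. Choose a prime of $\bbT$ above $\fs'$, and apply Proposition \ref{prop_lgc} to the maximal ideal containing it. We obtain a lifting $\rho$ of $\rhob$ to $A$, whose traces generate $A$. It satisfies (D1) and (D2), and it is unipotent on $I_v$ for each $v \in Q_F$. Modulo $\fs$ it is the universal deformation over $R_\chi$, because the two have the same traces.

The ring $R_\chi$ is formally smooth, so the point of Proposition \ref{prop_irrational}(1) lifts to a map $R_\chi \to \cO$. For each $v \in Q_F$, there is then an element $\tau \in I_v$ such that $(\rho(\tau) - 1)^{n-1}$ has non-zero image in $M_n(\cO)$. The monodromy operator $N$ of $\rho|_{G_v}$ is therefore regular nilpotent over the fraction field of $A$. The flag of kernels of the powers of $N$ is stable under $G_v$. Its graded pieces are unramified, and consecutive pieces differ by $\epsilon$. By Lemma \ref{lem_twist}, $\rho$ satisfies (D3).

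For $w \in W$, the characters $\psi_{w,i}|_{I_w}$ have finite order and take values in the domain $A$. They agree with $\chi_{w,i}$ modulo $\fs$, which has residue characteristic $0$, so they are equal to $\chi_{w,i}$. It follows that $\rho$ defines a surjection $R_\chi \to A$. Hence $\dim A \leq l_0 + 1$, and $\fs' = \fs$.

Finally, Proposition \ref{prop_w} provides infinitely many choices of $w_0$, with $p$, $S_0$ and $Q$ held fixed. The representation carried by $Z$ is unramified outside $S$, and it is ramified above $w_0$ because $\chi \neq 1$. Different choices of $w_0$ therefore give different sets of ramified places.
\end{proof}

\begin{remark}
The families $Z_1$ and $Z_\chi$ lie in the same Hecke algebra and have the same reduction modulo $\varpi$. The first is conjugate self-dual and passes through the cusp form $\Pi$. The existence of a classical point on a Hida family thus cannot be detected from its special fibre.
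\end{remark}

\end{document}
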